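\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
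\newcommand{\fp}{\mathfrak{p}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sw}{\mathsf{s}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Watkins' conjecture]{Selmer groups modulo $2$ and a proof of Watkins' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with modular degree $m_E$. We prove that $2^{\rk E(\Q)}$ divides $m_E$, as Watkins conjectured in 2002. There is no hypothesis on the conductor, the reduction types or the Galois image. If $E$ has no rational point of order $2$, we show that the order of the $2$-Selmer group divides $m_E$.

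The proof converts Selmer classes into denominators of adjoint cohomology classes, and bounds these denominators by $m_E$. For curves of square discriminant the usual auxiliary primes do not detect the Selmer group. There we deform the homology of the modular curve at primes with trivial Frobenius, and compute exactly how the modular degree varies in the deformation.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$ and discriminant $\Delta$, and let $m_E$ be the least degree of a nonconstant morphism $X_0(N)\to E$ over $\Q$. On the basis of extensive computations, Watkins \cite[Conjecture~4.1]{Wat} proposed that $2^{\rk E(\Q)}$ always divides $m_E$. Write $r(E)\ge\rk E(\Q)$ for the corank of the $2^\infty$-Selmer group of $E$. We prove the conjecture in the following form.

\begin{theorem}[Watkins' conjecture]\label{thm:main}
For every elliptic curve $E/\Q$,
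\[
2^{r(E)}\mid m_E .
\]
\end{theorem}

When $E[2]$ is irreducible, the $2$-torsion of the Tate--Shafarevich group contributes as well.

\begin{theorem}[Selmer divisibility]\label{thm:selmer}
If $E(\Q)[2]=0$, then $\#\Sel_2(E/\Q)$ divides $m_E$.
\end{theorem}

Previous unconditional results concern small rank or special families. Calegari and Emerton \cite{CE} and Yazdani \cite{Yaz} restricted the curves of odd modular degree, and Kazalicki and Kohen \cite{KK} completed the proof that these have rank $0$. Kazalicki and Slijep\v cevi\'c \cite{KS} used Gross vectors modulo $2$ to obtain $4\mid m_E$ for prime conductor, positive rank and root number $+1$. This settles rank $2$ for such curves. Atkin--Lehner involutions give powers of $2$ in $m_E$ \cite{DK}. Combined with descent and twisting, such bounds prove the conjecture for various families with a rational point of order $2$; see \cite{EP,CP,Caro,HK,BK}.

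The conceptual explanation is due to Dummigan \cite{Dum}. He mapped the $2$-Selmer group to the tangent space of a deformation ring and derived the conjecture, for a class of semistable curves, from a hypothetical $2$-adic $R=\mathbb T$ theorem. We start from the same map, but we neither assume nor prove such a theorem.

Here is an outline of the proof. Let $T$ be the $2$-adic Tate module. The parametrization gives maps $\iota\colon T\to H_1(X_0(N),\Z_2)$ and $\pi$ in the opposite direction, with $\pi\iota=m_E$. An auxiliary prime determines a cohomology class with values in $\End(T)\otimes\Q$, ramified at that prime. Since $E[2]$ is a direct summand of $\End(E[2])$, reciprocity with $2$-Selmer classes forces these classes to have denominators. We show that $\pi\iota$ clears the denominators of their determinants (Lemma~\ref{lem:det}). At bad primes the Kummer condition need not match the adjoint one. The discrepancy is made up by automorphisms of the modular curve.

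If the mod $2$ image is $S_3$, level-raising primes suffice. If it is $C_3$, then $E[2]$ is reducible over $\F_4$ and no Frobenius element is a transposition, so a new device is needed. At a prime $q$ with trivial Frobenius $F_q$, we deform the homology over $\Z_2[[a]]$ so that a generator of inertia acts by $1+a(F_q-1)$. The maps $\iota$ and $\pi$ survive, and $\pi\iota$ is multiplied by an explicit Galois-cohomological determinant (Proposition~\ref{prop:trivial}). Comparing $a=0$ with generic $a$ gives the divisibility up to one factor $2$, which is recovered separately. Curves with a rational point of order $2$ are treated by descent and a count of CM points.

Several tools are borrowed. The auxiliary levels are those of Ribet \cite{Rib90} and Taylor--Wiles \cite{TW}, and we pass to the limit with ultrafilters as in \cite{NT,Sw}. Bounding adjoint Selmer groups by the modular degree goes back to Flach \cite{Fl}; see \cite{KP} for recent bounds under the Taylor--Wiles hypothesis. Our use of $\Ext$ groups was suggested by \cite{IKM,Ven}. Trivial primes appear in \cite{HR}, and our condition at them interpolates the unramified and transverse conditions of \cite{MR}.

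Section~\ref{sec:auto} treats automorphisms and twists, and Section~\ref{sec:torsion} proves Theorem~\ref{thm:main} in the presence of rational $2$-torsion. Sections~\ref{sec:local} and~\ref{sec:homology} contain the local and homological preparations for Theorem~\ref{thm:selmer}. That theorem is proved in Section~\ref{sec:S3} for image $S_3$, and in Sections~\ref{sec:TW} and~\ref{sec:C3} for image $C_3$. Section~\ref{sec:examples} gives an application and examples.

\section{Automorphisms and quadratic twists}\label{sec:auto}

Every parametrization factors through the optimal curve, so we may assume that $E$ is optimal. We write $f$ for its newform and $m_f=m_E$. Put $n=v_2(N)$. A bracket $[\,\cdot\,]$ equals $1$ if the enclosed condition holds and $0$ otherwise, and $\sim$ means equality modulo squares. ``Type III'' includes type III$^*$.

Let $\cW$ be the group of automorphisms of $X_0(N)$ generated by the Atkin--Lehner involutions $w_\ell$ and, if $8\mid N$, by $t\colon z\mapsto z+\frac12$. In the latter case $t$ and $w_2$ generate a dihedral group of order $8$ commuting with the other $w_\ell$, and $t$ acts on $f$ by $-1$. Thus $\cW$ acts on $f$ by a character, whose kernel we call $\cW^+$, and
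\[
\#\cW=2^{g},\qquad g=g(N)=\#\{\ell\mid N\}+2\,[8\mid N].
\]

An odd prime $\ell$ is a \emph{twisting prime} if $E$ has type I$_m^*$ at $\ell$ for some $m\ge0$. Twisting by $\ell^*=\pm\ell\equiv1\pmod 4$ then gives a newform $f_0$ of level $M$ with $\ell^2\nmid M$. Put
\[
V_\ell=(\ell-1)\bigl((\ell+1)^2-a_\ell(f_0)^2\bigr)\quad\text{if }\ell\nmid M,
\qquad V_\ell=\ell^2-1\quad\text{if }\ell\mid M .
\]
The next lemma is the usual twisting formula \cite{Del,EP}, freed from Manin constants.

\begin{lemma}[Twisting]\label{lem:twist}
Suppose that $E[2]$ is irreducible, or that $f_0$ has an odd additive prime. Then $v_2(m_f)\ge v_2(m_{f_0})+v_2(V_\ell)$.
\end{lemma}

\begin{proof}
The hypothesis gives a Hecke operator $T_p$ (or $U_p$), $p\ne\ell$, whose eigenvalue on $f_0$ differs from its degree by an odd number. We have $m_f=4\pi^2(f,f)/\operatorname{covol}(L_f)$, with $L_f$ the period lattice, and Rankin's formula gives $(f,f)/(f_0,f_0)=V_\ell/\ell$. Let $f_0'$ be obtained from $f_0$ by deleting the coefficients of index divisible by $\ell$. It is the twist of $f$, so the periods of $\sqrt{\ell^*}f_0'$ lie in $L_f$. It therefore suffices to show that the periods of $f_0'$ generate $L_{f_0}$ at $2$.

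Let $\psi\colon\Gamma_0(M)\to\Q_2/\Z_2$ be the period map followed by a homomorphism killing the periods of $f_0'$. We show that $\psi=0$. Let $M'$ be the prime-to-$\ell$ part of $M$. The Iwahori subgroup $\Gamma_0(M'\ell)$ and $z\mapsto z+1/\ell$ generate a conjugate $\Gamma'$ of $\Gamma_0(M')$. Since $f_0-f_0'$ is invariant under this translation, the restriction of $\psi$ to the principal congruence subgroup of level $\ell$ in $\Gamma'$ is $\Gamma'$-invariant. As $H^i(\SL_2(\F_\ell),\Q_2/\Z_2)=0$ for $i=1,2$, it extends uniquely to a $T_p$-eigenvector $\psi'$ on $\Gamma'$.

On $\Gamma_0(M'\ell)$ the difference $\psi-\psi'$ is a character of the lower right entry. On such characters $T_p$ acts by its degree, so $\psi=\psi'$ there. Hence $\psi$ extends to $\Gamma'$. It also extends to $\Gamma_0(M')$, by applying $w_\ell$ if $\ell\mid M$. So it extends to their amalgam, a congruence subgroup of $\SL_2(\Z[1/\ell])$, and its kernel is a congruence subgroup \cite{Ser}. Since $\psi$ kills parabolic elements, it is a character of the lower right entry, and so it vanishes.
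\end{proof}

\section{Curves with a rational point of order $2$}\label{sec:torsion}

In this section $E$ has a rational point of order $2$ and $r=r(E)\ge1$, so that $L(E,1)=0$ \cite{Kol}. We compare descent with the action of $\cW$. An odd additive prime is now either a twisting prime or of type III. Let $a$ be the number of odd additive primes. At a bad prime, $E^0$ denotes the identity component of the N\'eron model.

\subsection{Descent and cusps}

Let $E\to E'$ be a $2$-isogeny with kernel $\langle e\rangle$ and dual kernel $\langle e'\rangle$. Let $\cS,\cS'\subset\Q^\times/\Q^{\times2}$ be the two Selmer groups, where $\cS$ contains the values of $x-x(e)$. Their local conditions $\cS_v,\cS'_v$ are orthogonal complements for the Hilbert symbol, and $r\le\dim\cS+\dim\cS'-2$.

At a good prime both conditions consist of classes of even valuation. The same holds at $2$ if $n=2$, because the component groups then have odd order. At a multiplicative prime exactly one of $e,e'$ lies in the identity component, and if $e$ does, then $\cS_\ell$ is unramified. One of $\cS_\infty,\cS'_\infty$ is trivial. So $\cS\subset\langle\Omega\rangle$ and $\cS'\subset\langle\Omega'\rangle$, for sets $\Omega,\Omega'$ as follows: $-1$ and each multiplicative prime lie in exactly one of them, and each additive prime lies in both, except that $2$ lies in neither if $n=2$.

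At a prime of type III, both local conditions are generated by a class of odd valuation. Hence Selmer elements prime to such a prime $\ell$ are squares modulo $\ell$. Let $\delta$ be the $\F_2$-rank of the matrix of symbols $\leg p\ell$, where $\ell$ has type III and $p$ runs over the other primes in $\Omega\cup\Omega'$. We obtain
\begin{equation}\label{eq:descent}
r\le g+a-1-[4\mid N]-\delta .
\end{equation}

Let $\phi\colon X_0(N)\to E$ be the parametrization with $\phi(\infty)=0$, multiplied by an odd integer so that the cusps have $2$-power order. An element $w\in\cW$ acts on $E$ by $P\mapsto\pm P+\phi(w\infty)$. Let $\Psi$ be the group of translations induced by $\cW^+$, and let $\phi'\colon X_0(N)/\cW^+\to E/\Psi$ be the induced map. Then
\begin{equation}\label{eq:degree}
v_2(m_E)=g-[\cW\ne\cW^+]-\log_2\#\Psi+v_2(\deg\phi').
\end{equation}

For $\ell\mid N$, consider the locus on $X_0(N)_{\Z_\ell}$ where the $\ell$-part of the level structure is multiplicative. It is smooth with connected fibres \cite{KM}, and it contains the cusps $w_d\infty$ with $\ell\nmid d$. So $\phi$ maps it to $E^0$. Since $L(E,1)=0$ we have $\phi(w_N\infty)=0$, and the same holds for the locus where the $\ell$-part is \'etale. Thus $\phi(w\infty)\in E^0(\Q_\ell)$ for all $w\in\cW$ and all $\ell\mid N$.

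At an additive prime, $E^0(\Q_\ell)[2^\infty]$ is trivial for odd $\ell$ and has order at most $2$ for $\ell=2$. At a multiplicative prime it is cyclic, and $\cW$ has exponent $2$ when $4\nmid N$. Therefore
\begin{equation}\label{eq:psi}
\#\Psi\le2,\qquad\text{and}\qquad \Psi=0\ \text{ if }a\ge1 .
\end{equation}
If $L(E,1)\ne0$ but $\ell$ is an odd additive prime, the same argument shows that the generators of $\cW$ other than $w_\ell$ fix $0\in E$. Hence $v_2(m_f)\ge g-2$ for any form with an odd additive prime.

\subsection{Two or more odd additive primes}

The following lemma makes no assumption on $L(E,1)$.

\begin{lemma}[Twisting idempotents]\label{lem:idem}
If $a\ge2$ and all odd additive primes have type III, then $v_2(m_f)\ge g+a-1-\delta$.
\end{lemma}

\begin{proof}
For a set $I$ of these primes, let $f_I$ be the twist of $f$ by the product of the characters $\leg\cdot\ell$, $\ell\in I$. It is a newform of level $N$. The $f_I$ are distinct, since a curve with CM by a field of odd discriminant has at most one prime of type III. Twisting at $\ell$ preserves the sign of $w_\ell$, and multiplies that of $w_p$, $p\ne\ell$, by $\leg p\ell^{v_p(N)}$. So the subgroup $\cW_1$ fixing every $f_I$ has index at most $2^{\delta+1}$.

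Let $\epsilon_\ell^+$ and $\epsilon_\ell^-$ project a $q$-expansion onto the indices that are residues, respectively nonresidues, modulo $\ell$. They are combinations of translations by multiples of $1/\ell$ with coefficients in an unramified extension $\cO$ of $\Z_2$, and they act on $H^1(X_0(N),\cO)$. Let $\xi_1,\xi_2$ be the pullbacks of a basis of $H^1(E,\Z)$. The classes $\prod_\ell\epsilon^\pm_\ell\xi_i$ are permuted up to sign by $\cW$, and fixed by $\cW_1$. Their $\cO$-span $L$ contains $\xi_1$ and $\xi_2$.

We claim that $\xi\{\infty,w\infty\}\in\cO$ for $\xi\in L$ and $w\in\cW$. It suffices to check generators, and $t\infty=\infty$. For $w=w_p$, choose an odd additive prime $\ell\ne p$. The cusps $w\infty+j/\ell$ are all $\Gamma_0(N)$-equivalent, and $\sum_{j\bmod\ell}\xi\{\infty,w\infty+j/\ell\}=0$ because $U_\ell\xi=0$. This proves the claim.

Hence $\xi=\prod_\ell\epsilon_\ell^+\xi_1$ and $\xi_2$ descend to integral classes on $X_0(N)/\cW_1$. The $f$-component of $\xi$ is $2^{-a}\xi_1$, so their cup product there is $\pm2^{-a}m_f/\#\cW_1$. It lies in $\cO$.
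\end{proof}

We can now prove Theorem~\ref{thm:main} for $a\ge2$. Removing a twisting prime $\ell$ lowers $g+a$ by $2$ if $\ell$ becomes good, and by $1$ if it becomes multiplicative. In both cases $v_2(V_\ell)\ge3$. If at least two primes have type III, we remove all twisting primes and conclude by \eqref{eq:descent} and Lemmas~\ref{lem:twist} and~\ref{lem:idem}.

Otherwise we remove all odd additive primes but one, keeping the prime of type III if there is one. The resulting form, of level $N_0$, satisfies $v_2(m_{f_0})\ge g(N_0)-2$, while its descent bound is at most $g(N_0)$. So it is enough that $v_2(V_\ell)$ exceed the contribution of each removed prime to $\#\Omega+\#\Omega'$ by $2$. This is clear unless $\ell$ becomes good and $v_2(V_\ell)=3$. In that case the reduction has order $2$ modulo $4$, so $E(\Q_\ell)[2^\infty]=\langle e\rangle$, and likewise for $E'$. Then $\cS_\ell$ and $\cS'_\ell$ have even valuation, and $\ell$ may be dropped from both sets.

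\subsection{At most one odd additive prime}

Suppose that $a\le1$ and $v_2(m_E)<r$. By \eqref{eq:descent}--\eqref{eq:psi}, we then have $4\nmid N$, $\cW\ne\cW^+$ and $\#\Psi=2^{1-a}$, and $\deg\phi'$ is odd. Moreover $\cS=\langle\Omega\rangle$ and $\cS'=\langle\Omega'\rangle$ for every $2$-isogeny in the isogeny class.

\begin{lemma}\label{lem:D}
The group $\cW/\cW^+$ acts on $E/\Psi$ by $-1$. There are a rational point $e_0$ of order $2$ on $E/\Psi$ and a squarefree divisor $D>1$ of $N$ with the following property. For every prime $\ell\mid D$, the point $e_0$ lies outside the identity component at $\ell$, we have $\ell\equiv1\pmod4$, and all primes dividing $N$ but not $D$ are squares modulo $\ell$.
\end{lemma}

\begin{proof}
If $a=1$, let $D=\ell$ be the additive prime and let $e_0$ be any rational point of order $2$. All $\phi(w\infty)$ vanish. Since $\ell\in\cS\cap\cS'$, both local conditions at $\ell$ equal $\langle\ell\rangle$, which gives the rest.

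Let $a=0$. Write $\Psi=\langle e\rangle$, $E'=E/\Psi$ and $e_0=e'$. Then $e\in E^0$ and $e_0\notin E'^0$ at every bad prime.

Suppose that $E'$ has full rational $2$-torsion. Being semistable, it has the form $y^2=x(x-A)(x+B)$ with coprime $A\equiv-1\pmod4$ and $B\equiv0\pmod{16}$. Its bad primes divide $A$, $B/16$ or $A+B$, according to which point of order $2$ lies in $E'^0$. If only one of these three classes is nonempty, then $N\in\{15,17\}$ and $L(E,1)\ne0$. So in our situation exactly two classes are nonempty.

If some $\phi(w\infty)$ had nonzero image in $E'$, a multiple of that image would be a second point of order $2$, lying in $E'^0$ at all bad primes. We have just excluded this, so the action is by $-1$.

We next find a $2$-isogeny for which the set among $\Omega,\Omega'$ not containing $-1$ is nonempty. For $E\to E'$, the set $\Omega'$ contains every bad prime, so we are done if $-1\in\Omega$. Otherwise $\cS=1$, so $E'$ has full rational $2$-torsion, and either of its other two isogenies works. Let $D$ be the product of the primes in that set. At a prime $\ell\mid D$, the other Selmer group has unramified local condition and is orthogonal to $\ell$. So its generators, which are $-1$ and the bad primes not dividing $D$, are squares in $\Q_\ell$.
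\end{proof}

Since $\deg\phi'$ is odd, the involution $\cW/\cW^+$ has an odd number of fixed points above $e_0$, counted with multiplicity. We obtain a contradiction by showing that this number is even.

Such a point comes from a noncuspidal point $(A,C)$ of $X_0(N)$ fixed by a unique $w_d\notin\cW^+$. So $A$ has an endomorphism with kernel the $d$-part of $C$. If a prime $\ell\mid D$ did not divide $d$, it would split in the CM field, and the $\ell$-part of $C$ would reduce to a multiplicative or an \'etale subgroup. The point would then map to the identity component at $\ell$. Hence $D\mid d$, and the endomorphism is $\sqrt{-d}$.

Fix $d$, and consider the curves with CM by an order that agrees with $\Z[\sqrt{-d}]$ at the primes dividing $D$. Genus theory gives them signs $\chi(A)=\pm1$ such that $\chi(A)\chi(A')=\leg{\deg\alpha}{D}$ for every isogeny $\alpha\colon A\to A'$ of degree prime to $D$. An automorphism over $\Q(\sqrt{-d})$ that negates $\sqrt D$ reverses these signs.

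The sign is constant on $\cW$-orbits. For $w_p$ with $p\nmid D$, this follows from $\leg pD=1$. For $p\mid D$, put $p'=p^{v_p(N)}$. The endomorphism $p'+\sqrt{-d}$ gives an isogeny of degree $p'+d/p'$ from the quotient of $A$ by the $p$-part of $C$ back to $A$. By Lemma~\ref{lem:D} and quadratic reciprocity, $\leg{p'+d/p'}{D}=1$.

So the fixed points above $e_0$ split into two sets exchanged by Galois, and their number is even. This proves Theorem~\ref{thm:main} when $E(\Q)[2]\ne0$.

\section{The adjoint representation and the Kummer conditions}\label{sec:local}

From now on $E(\Q)[2]=0$, and we prove Theorem~\ref{thm:selmer}. Let $E_0$ be the optimal curve, of conductor $N_0$, obtained by removing all twisting primes. Let $\rho$ be the representation on $T=T_2E_0$, with image $G$. Let $B\subset\End(T)$ be the trace-zero part, and put $V=T/2=E[2]$.

Fix $\tau\in G_\Q$ generating a pro-$3$ group, with $\rho(\tau)$ of order $3$. Write $\F_4=\F_2[\omega]$, where $\omega$ is its reduction. Sending a nonzero vector to the transposition that fixes it gives an orthogonal decomposition $\End(V)=\F_4\oplus V$. The projection $\pr$ to $V$ satisfies
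\begin{equation}\label{eq:pr}
\langle e,\pr Y\rangle=\tr Y+\langle e,Ye\rangle\qquad(0\ne e\in V),
\end{equation}
where $\langle\,,\rangle$ is the Weil pairing. No cubic field is unramified outside $2$, so $V$ is ramified at some odd prime.

\subsection{Inflated classes}

The congruence filtration on the kernel of $G\to\GL(V)$ has $\tau$-stable graded pieces in $\F_4\oplus V$. Let $k\in[1,\infty]$ index the first piece containing $V$. Squaring shows that all later pieces contain $V$, and that $V$ occurs at most once in the Frattini quotient. Hence $H^1(G,V)=0$ if $k=\infty$, and otherwise $H^1(G,V)$ is free of rank one over $\End_G(V)$.

Modulo $2^k$, the group $G$ normalizes $\langle\rho(\tau)\rangle$. Writing $g=(1+2^kY)g_0$ with $g_0$ in the normalizer, we get a generator $\eps(g)=\pr Y$ of $H^1(G,V)$. If $g$ is a transposition modulo $2$ with fixed vector $e$, then
\begin{equation}\label{eq:trace}
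\tr g\equiv2^k\langle e,\eps(g)\rangle\pmod{2^{k+1}} .
\end{equation}
Let $c$ be complex conjugation. If $\Delta>0$, then $c\equiv1\pmod2$. Let $t^\pm$ be its eigenvectors. Then \eqref{eq:pr} gives $k=1$ and $\eps(c)=t^++t^-$.

\subsection{Local losses}

Let $\cC_v\subset H^1(\Q_v,V)$ be the Kummer image of $E(\Q_v)$, and put $h_v=\dim E(\Q_v)[2]$. Let $H^1_f(\Q_2,B)$ be the preimage of the Bloch--Kato subspace, and let $H^1_f=H^1$ at the other places. Put
\[
\cL_v=\pr H^1_f(\Q_v,B),\qquad l_v=\dim\cC_v/(\cC_v\cap\cL_v^\perp).
\]

If $E$ is ordinary or multiplicative at $2$, let $T^0\subset T$ be the multiplicative line. Call a class \emph{ordinary} if its image in $H^1(\Q_2,\Hom(T^0,T/T^0))$ vanishes. For a class in $H^1_f$ this image is torsion. The torsion subgroup has order $2$, and its generator reduces to the character $\chi_{-1}$ of $\Q_2(i)$. So the ordinary classes have index at most $2$. Let $l_2^\flat\ge l_2-1$ be defined like $l_2$, using ordinary classes only.

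\begin{lemma}[Local losses]\label{lem:loss}
\begin{enumerate}
\item We have $l_\infty\le[\Delta>0]$, $l_2\le1+h_2$, and $l_\ell\le h_\ell$ for odd $\ell$. At a good odd prime $l_\ell=0$.
\item At an odd multiplicative prime $l_\ell\le1$, and $l_\ell=0$ if $v_\ell(\Delta)$ is odd.
\item If $n\in\{0,2\}$, then $H^1_{\rm ur}(\Q_2,V)\subset\cC_2\cap\cL_2^\perp$, so $l_2\le1$. For good supersingular reduction, $l_2=0$.
\item For ordinary or multiplicative reduction at $2$ we have $l_2^\flat\le1$. Moreover $l_2^\flat=0$ if the reduction is good or $v_2(\Delta)$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the dimension of $\cC_v$, and from the fact that at a good odd prime all classes in $H^1(\Q_\ell,B)$ are unramified.

For (b), let $e_1$ be the point of order $2$ in $E^0$, and let $\chi$ be the unramified quadratic character. Then $\chi e_1\in\cC_\ell$ by Lang's theorem. By \eqref{eq:pr}, $\langle e_1,\cL_\ell\rangle$ comes from $H^1(\Q_\ell,\Z_2(-1))$, which is unramified. So $\chi e_1\in\cL_\ell^\perp$. This class is nonzero if $h_\ell=2$ or if $V$ is ramified, which proves (b).

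In (c), $E$ acquires good reduction over an extension $K$ with odd ramification index $e_K$. A class in $H^1_f$ defines the Tate module of a $2$-divisible group over $\cO_K$ \cite[Corollary~2.2.6]{Kis}. By \cite{Fon}, its reduction is trivial on the upper ramification groups $G_K^u$ with $u>2e_K-1$. So the field it cuts out contains no square root of an element of odd valuation of an unramified extension of $\Q_2$. Every unramified class is a corestriction, from such an extension, of a class $\chi e$. This gives the orthogonality. Unramified classes lie in $\cC_2$ because the component group has odd order.

In the supersingular case, $H^1(\Q_2,V)$ has order $4$ and is the kernel of the norm on the square classes of $\Q_2(\sqrt[3]2)$. The class of $3(1+\sqrt[3]2)$ has ramification break $5/3>1$. So the classes obeying Fontaine's bound form at most a line. That line contains both $\cC_2$ and $\cL_2$.

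For (d), an ordinary class is represented by an upper triangular cocycle. Its diagonal is unramified, because the deformation is Hodge--Tate. Its projection is therefore $\chi_ue_1$ for some $u\in\Q_2^\times$. If $u$ is a unit, this class lies in $\cC_2$. In the good case $u$ is a unit by the proof of (c). If $v_2(\Delta)$ is odd we may take $u$ to be a unit, since $\chi_\Delta e_1=0$.
\end{proof}

\subsection{Square discriminant}

Suppose that the mod $2$ image is $C_3$, so that $h_v\in\{0,2\}$. By \eqref{eq:pr}, $\langle e,\eps\rangle$ is the square class of $-\prod_{e'\ne e}(x(e)-x(e'))$. Also $\eps$ is the reduction of a generator of the torsion subgroup of $H^1(\Q,B)$, namely the coboundary of $(2\rho(\tau)+1)/4$. In particular $\eps\in\cL_v$ for all $v$. Let $\cZ_v$ be the group of quadratic characters $\chi$ such that $\chi\cdot\mathrm{id}$ lifts to $H^1_f(\Q_v,B)$.

\begin{lemma}[Scalar classes]\label{lem:scalar}
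\begin{enumerate}
\item We have $\cZ_\infty=0$. For odd $\ell$ we have $\dim\cZ_\ell\le1$, and $\cZ_\ell$ is unramified unless $E_0$ is multiplicative at $\ell$.
\item If $E_{\Q_2}$ is a quadratic twist of an ordinary or multiplicative curve, then $\cZ_2$ is unramified.
\item If $\chi_2\in\cZ_2$, then $\omega\eps\notin\cL_2$.
\item If $E$ is multiplicative at $\ell$ and $v_\ell(\Delta)\equiv2\pmod4$, then $\omega\eps\notin\cL_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local Euler characteristic formula gives $\dim\cL_\ell+\dim\cZ_\ell=1+h_\ell+[\ell=2]$.

(a) Real cocycles are off-diagonal. At a multiplicative prime, $\Z_2(1)\subset B$ shows that $\cL_\ell\supset H^1(\Q_\ell,\mu_2)e_1$, which has dimension $2$. At an odd additive prime of $E_0$ we have $h_\ell=0$, and $B$ has an invariant vector reducing to the identity, so the unramified character lifts. Good primes are clear.

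(b) A class with scalar reduction has trivial lower left entry modulo $2$. So it is ordinary, and its diagonal is unramified.

(c) Suppose that $\chi_2\in\cZ_2$ and $\F_4\eps\subset\cL_2$. If $h_2=0$, then $\dim\cL_2\le1$, so $\eps=0$ locally. Adding the expressions for $\langle e,\eps\rangle$ at two points then writes $-1$ as a sum of two squares in a cubic extension of $\Q_2$, which is impossible.

If $h_2=2$, the coboundaries of elements of $\frac12B$ give $\chi_{-1}V\subset\cL_2$. As $\dim\cL_2\le3$, we get $\F_4\eps=\chi_{-1}V$. So the Legendre parameter $\lambda$, normalized by $v_2(\lambda)>0$, satisfies $\lambda\sim\pm1$ and $1-\lambda\sim\pm1$. This forces $16\mid\lambda$, contradicting (b).

(d) All classes in $\langle e_1,\cL_\ell\rangle$ have even valuation. But $\langle e_1,\omega\eps\rangle=\langle e_2,\eps\rangle$ for some $e_2\ne e_1$, and this has valuation $v_\ell(\Delta)/2$ modulo $2$.
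\end{proof}

\section{Modular homology and auxiliary primes}\label{sec:homology}

This section sets up the modules used for both images and proves the determinant lemma.

\subsection{The base curve}\label{ss:base}

For each imaginary quadratic field unramified outside $6N$, choose an inert prime $p\nmid6N$, and let $P$ be their product. We add $\Gamma_0(P)$ to the level. According to the choice of degeneracy maps at $p$, this multiplies $\pi\iota$ by $a_p$ or by $p+1$.

For a field other than $\Q(\sqrt\Delta)$ we take $a_p$ odd. For $\Q(\sqrt\Delta)$ we take $p\equiv1\pmod4$ if $\Delta\not\sim-1$. If $\Delta\sim-1$, we take $a_p\equiv2\pmod4$ when $k=1$, using \eqref{eq:trace}, and $p\equiv3\pmod8$ when $k\ge2$. Thus $v_2(\pi\iota)$ increases by
\begin{equation}\label{eq:cost}
\gamma_P=[\Delta<0]+[\Delta\sim-1\text{ and }k\ge2].
\end{equation}

The \emph{base curve} $X$ will be $X_0(N_0P)$ or a slight variant. It comes with a finite group $\cK$ of automorphisms, induced by adelic elements at primes dividing $N_0$. A nontrivial stabilizer of a noncuspidal point, in any characteristic prime to $P$, would give a quasi-isogeny of finite order modulo $\Q^\times$. This would generate one of our quadratic fields and fix a line in the $p$-torsion for each $p\mid P$. So $\cK$ acts freely away from the cusps, and there are no elliptic points.

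Let $\fm$ be the maximal ideal of the prime-to-level Hecke algebra attached to $V$, and put $H=H_1(X,\Z_2)_\fm$. Localization at $\fm$ kills $H_0$ and $H_2$. For image $S_3$ it also kills the boundary, and for image $C_3$ our group $\cK$ will act freely on the cusps. Hence $H$ is projective over $\Z_2[\cK]$, and the same holds after adding level at other primes.

Suppose that $\Xi$ is a $\cK$-lattice and that $\iota\colon\Xi\otimes T\to H$ and $\pi\colon H\to\Xi\otimes T$ are equivariant. For projective modules the norm identifies coinvariants with invariants. So we obtain maps between $T$ and $\Hom_\cK(\Xi,H)$, and their composite is
\begin{equation}\label{eq:gain}
\pi\iota\cdot\rk\Xi/\#\cK .
\end{equation}

We use Ihara's lemma \cite{Rib84,DT} in the following form. For a new prime $q$, the two degeneracy maps give a surjection from the $\fm$-part of the homology at level $\Gamma_0(q)$ onto $H^2$, and dually a split injection of $\Z_2$-modules in the other direction. The obstruction is Eisenstein, and for image $C_3$ it is a Shimura subgroup, on which $T_p=p+1$. Since some $a_p$ is odd, it is prime to $\fm$.

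\subsection{Ultraprimes}

Fix a finite set $S$ of places containing those dividing $2NP\infty$, and a nonprincipal ultrafilter on the positive integers. An \emph{auxiliary prime} $q$ is a sequence of primes $q_\nu\to\infty$. It has a Frobenius element $F_q$ and a tame generator $\sigma_q$ in $\bG=\prod_\nu G_\Q$, and $\rho$ extends to $\bG$ by taking limits.

For a finite set $Q$ of auxiliary primes and a finite module $L$, let $H^1(Q,L)$ be the ultraproduct of the groups $H^1(G_{S\cup Q_\nu},L)$. These have bounded order. For lattices and divisible modules we take limits. Reciprocity and Poitou--Tate duality pass to these groups; see \cite{Sw}. A new prime \emph{with Frobenius $\gamma\in\bG$} is one chosen by Chebotarev's theorem so that $F_q$ agrees with $\gamma$ on $\rho$, on all classes unramified outside $S$ and the primes chosen earlier, and on any Kummer extensions that we specify.

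Let $\cV_Q\subset H^1(Q,\End T)\otimes\Q$ consist of the classes lying in $H^1_f$ at $2$. A class is \emph{integral} if it has a cocycle with values in $\End T$. The Bloch--Kato Selmer group of $\End T\otimes\Q$ vanishes \cite[Theorem~B and \S5]{NT}. (This includes the CM curves that occur here, whose CM fields are not contained in $\Q(\mu_{2^\infty})$.) The dual Selmer group has the same dimension. So Poitou--Tate duality gives an isomorphism
\begin{equation}\label{eq:PT}
\cV_Q\xrightarrow{\ \sim\ }\bigoplus_{q\in Q}\bigl(\End T\otimes\Q(-1)\bigr)^{F_q},\qquad\theta\mapsto(\theta(\sigma_q))_q .
\end{equation}

Let $M_\nu$ be the $\fm$-part of the homology of $X$ with some level structure added at $Q_\nu$. Let $R_\nu$ be its algebra of Galois traces and determinants, and let $\fp_\nu$ be the kernel of the character $\lambda$ given by $\rho$. The \emph{patched module} $M$ is the inverse limit over $j$ of the ultraproducts of the $M_\nu/\mathfrak n^j$. Here $\mathfrak n$ is generated by $2$ and the augmentation ideal of the diamond operators, if there are any.

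The ring $\prod_\nu R_\nu$ acts on $M$. We write $R$ for its image in the endomorphisms of whichever subquotient of $M$ is under discussion, after extending scalars to a power series ring $\Lambda$ over $\Z_2$. We write $\fp$ for the kernel of $\lambda\colon R\to\Lambda$. When necessary we adjoin finitely many further operators to $R$.

\begin{lemma}[Tangent vectors]\label{lem:tangent}
The ideal $\fp$ is finitely generated. After adjoining a cube root of unity, $M_\fp\cong M'\otimes R_\fp^2$, where $\bG$ acts through a representation $\rho_R$ on $R_\fp^2$. Moreover $\rho_R\equiv(1+\theta)\rho\pmod{\fp^2}$ for a cocycle $\theta$ with class in $\cV_Q\otimes\fp R_\fp/\fp^2R_\fp$.
\end{lemma}

\begin{proof}
The Galois image on $M_\nu$ is an extension of the mod $2$ image by a pro-$2$ group, and it is unramified outside a bounded number of primes. So it has a bounded number of generators. By the trace identities for $2\times2$ matrices, the same holds for $\fp_\nu$, and for the $R_\nu$-module $A_\nu\subset\End(M_\nu)$ spanned by Galois. This gives the first claim. The idempotents of $\tau$ and the irreducibility of $\rho$ turn the Cayley--Hamilton algebra over $R_\fp$ into a matrix algebra.

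A derivation at $\lambda$ gives a first-order deformation of $\rho$. By the bounds above, each finite quotient of a lattice in it is a quotient of a power of $A_\nu$ for almost all $\nu$. So its class lies in $H^1(Q,\End T)\otimes\Q$. The $A_\nu$ have Hodge--Tate weights $0,1$ and become semistable over a fixed extension of $\Q_2$. By Liu's theorem on limits of torsion semistable representations \cite{Liu}, the deformation is de Rham. Finally $H^1_g=H^1_f$ for $\End T\otimes\Q$, by purity.
\end{proof}

By Nakayama's lemma, elements of $\fp$ generate $\fp R_\fp$ as soon as their differentials separate the tangent vectors allowed by the relations holding on the module.

\subsection{The determinant lemma}

Write $T_\Lambda=T\otimes\Lambda$. Let $M$ be a module as above, and let $\pi\colon M\to T_\Lambda$ be $R[\bG]$-linear. Let $z_1,\dots,z_s\in\fp$, and put
\[
M_j=z_1\cdots z_j\bigl(M/(z_{j+1},\dots,z_s)\bigr),\qquad
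E_j=z_1\cdots z_{j-1}\bigl(M/(z_{j+1},\dots,z_s)\bigr).
\]
We assume the following.
\begin{enumerate}[label=(D\arabic*)]
\item The sequences $0\to M_j\to E_j\to M_{j-1}\to0$ are exact, and $\pi$ kills the kernel of $z_1\cdots z_s$ on $M$.
\item The $z_i$ generate $\fp R_\fp$, and $\rho_R\equiv(1+\sum z_i\theta_i)\rho\pmod{\fp^2}$.
\item There is an equivariant map $\iota\colon T_\Lambda\to M_0$, killed by $x_1,\dots,x_m\in\fp$, with $\pi\iota=\eta\in\Lambda$.
\end{enumerate}
Write $x_j\equiv\sum_idx_j(\theta_i)z_i\pmod{\fp^2}$. Condition (D1) is automatic if the $z_i$ form a regular sequence on $M$.

\begin{lemma}[Integrality of determinants]\label{lem:det}
\begin{enumerate}
\item If $m=s$, then $\eta\det(dx_j(\theta_i))\in\Lambda$.
\item If $m=s-1$, the following class, obtained by expanding along the last column, is integral:
\[
\kappa=\eta\det\bigl(dx_1(\theta_i),\dots,dx_{s-1}(\theta_i),\ \theta_i\bigr)_{1\le i\le s}.
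\]
\item Let $M'\subset M$ be an $R$-submodule satisfying \textup{(D1)}, and let $T'\subset T$ be a saturated line. Suppose that $\iota(T')$ lies in $M'_0\subset M_0$ and that $\pi(M')\subset2^\mu T'_\Lambda$. Then the element in \textup{(a)} lies in $2^\mu\Lambda$. If $M'$ and $T'$ are stable under a subgroup of $\bG$, then on that subgroup the image of $\kappa$ in $\Hom(T',T/T')\otimes\Lambda$ is a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the polynomial ring in $x_1,\dots,x_m$ over the free associative $\Lambda$-algebra on the set $\bG$. Then
\[
\Ext^*_A(T_\Lambda,T_\Lambda)=\textstyle\bigwedge^*\Lambda^m\otimes(H^0\oplus H^1),
\]
where $H^0=\Lambda$ and $H^1$ is the module of functions $\bG\to\End T_\Lambda$ modulo coboundaries. Splice the sequences (D1), pull back by $\iota$, and push out by $\pi\circ(z_1\cdots z_s)^{-1}\colon M_s\to T_\Lambda$. This gives a class in $\Ext^s_A(T_\Lambda,T_\Lambda)$.

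Each $\theta_i$, together with the values $dx_j(\theta_i)$, is an element of $\Ext^1$ over $\mathbb K=\operatorname{Frac}\Lambda$. We claim that over $\mathbb K$ our class is $\pm\eta\,\theta_1\cup\dots\cup\theta_s$. The components of this product are the determinants in (a) and (b), so the claim proves both. Part (c) follows because the construction for $M'$ maps to the construction for $M$.

The Koszul complex $K(z;M)$ maps to the spliced complex: the summand indexed by $\{1,\dots,j\}$ maps by $z_1\cdots z_j$, and the other summands map to zero. So the composite $K(z;M)\to M_0\to T_\Lambda[s]$ is $\pi$ on the top term.

Localize at $\fp$. By Lemma~\ref{lem:tangent} and (D2), $\iota$ lifts to a map $R_\fp^2\to M_\fp$, whose composite with $\pi$ is $\eta$ times reduction. Write
\[
\rho_R(g)=\Bigl(1+\sum z_i\tilde\theta_i(g)\Bigr)\rho(g),\qquad x_j=\sum\tilde x_{ij}z_i,
\]
with coefficients lifting $\theta_i(g)$ and $dx_j(\theta_i)$. Replacing $z_i$ by indeterminates $Z_i$ makes $R_\fp[Z]^2$ an $A$-module mapping to $R_\fp^2$. Its Koszul complex on the $Z_i$ resolves $T\otimes R_\fp$. We may therefore compute the class on this module, and hence on its quotient $T\otimes\mathbb K[Z]/(Z_1^2,\dots,Z_s^2)$. There the $j$th sequence in (D1) is the extension $\theta_j$, which proves the claim.
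\end{proof}

\section{Proof for image $S_3$: level-raising primes}\label{sec:S3}

In this section $V$ is absolutely irreducible. Call $\gamma\in G_\Q$ \emph{admissible} if $\rho(\gamma)$ has eigenvalue $1$ and is a transposition modulo $2$. If $e_\gamma$ is its fixed vector in $V$, then $\xi\mapsto\langle e_\gamma,\xi(\gamma)\rangle$ is a functional on $H^1(\Q,V)$. Put
\[
\epsilon=[\Delta\sim-1\text{ and }k=1]+[\Delta\sim-2\text{ and }k=2].
\]

\begin{lemma}[Detection]\label{lem:detect}
The common kernel of these functionals has dimension at most $\epsilon$.
\end{lemma}

\begin{proof}
If $k=\infty$ or $\epsilon=1$, then $\Delta<0$ and $c$ is admissible. Otherwise there is a transposition $g\in G$ with $v_2(1+\det g)=k$. For $k=1$ this uses $\Delta\not\sim-1$. For $k\ge2$ we multiply $c$ by a suitable element of $G_{\Q(\sqrt\Delta)}$, using $\Delta\not\sim-2$ when $k=2$.

Commutators with $\rho(\tau)$ give an element $u=1+2^kY\in G\cap\SL_2(\Z_2)$ with $\tr(gY)$ odd. By successive approximation, $\tr(gu^x)$ takes every value in $2^k\Z_2$ as $x$ runs over $\Z_2$, and in particular the value $1+\det g$. This gives an admissible element, which detects $\eps$ by \eqref{eq:trace}.

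A class that is not inflated from $G$ maps $\ker\rho$ onto $V$. So it is detected after multiplying any admissible element by an element of $\ker\rho$.
\end{proof}

Usually we take $X=X_0(N_0P)$ and $\cK=\cW$, and $\Xi$ is the character of $f_0$. Then \eqref{eq:gain} divides $\pi\iota$ by $2^{g(N_0)}$. At one prime we may need more.

\begin{lemma}[A larger local group]\label{lem:type}
Let $V$ be ramified at the odd prime $\ell$, and suppose that $\ell$ has type III or that $\Delta\sim-1$. By changing $X$, $\cK$ and $\Xi$ at $\ell$, we can arrange that $\ell$ contributes a factor at least $4$ to the division in \eqref{eq:gain}.
\end{lemma}

\begin{proof}
Inertia at $\ell$ acts on $T$ through a finite cyclic group, and $v_\ell(N_0)=2j$. If $\ell\equiv1\pmod4$, the local representation is a principal series and $j=1$. If $\ell\equiv3\pmod4$, it is an unramified supercuspidal representation. Take principal level $\ell^j$ at $\ell$, and replace $\langle w_\ell\rangle$ by $\PGL_2(\Z/\ell^j)$. The newvector $v_0$ generates an irreducible representation, of dimension $\ell+1$ or $\ell^{j-1}(\ell-1)$ respectively. In both cases $4$ divides the group order divided by the dimension.

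Normalize the invariant form by $(v_0,v_0)=\varphi(\ell^j)$, the degree of the covering. Let $\Xi_1$ be the lattice of vectors $v$ with $\iota(v\otimes T)$ integral. By Poincar\'e duality, $\pi$ takes values in $\Xi_1^\vee\otimes T$, and $\pi\iota$ is its former value times the natural map $\Xi_1\to\Xi_1^\vee$. So it suffices to prove $\Xi_1^\vee\subset\Xi_1$ and to take $\Xi=\Xi_1^\vee$.

Let $\epsilon_U$ be the idempotent of the primitive characters of the unipotent subgroup $U$, which has odd order. The translates of $v_0$ by $U$ span a self-dual lattice in the image of $\epsilon_U$, so $\epsilon_U\Xi_1^\vee\subset\Xi_1$. In the supercuspidal case $\epsilon_U=1$. In the other case $\epsilon_U\Xi_1^\vee$ generates $\Xi_1^\vee$, unless $\Xi_1/2$ has a vector fixed by $\SL_2(\F_\ell)$. Such a vector would make $V$ a constituent of the homology at a level prime to $\ell$, contrary to its ramification.
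\end{proof}

Let $Q$ be a set of auxiliary primes with admissible Frobenius, and add level $\Gamma_0(q)$ for $q\in Q$. Adjoin the $w_q$ to $R$, and put $z_q=\tr((\sigma_q-1)\tau)$. If $E$ is ordinary or multiplicative at $2$, let $M_\nu^0\subset M_\nu$ be the part of multiplicative type. It is $H^1$ of the geometric special fibre at $2$, twisted by $\Z_2(1)$ and localized at $\fm$.

\begin{proposition}[Level raising]\label{prop:raise}
Let $M_\nu'$ be the module with the level at $q$ removed. The degeneracy maps give an exact sequence
\[
0\to(M_\nu')^2\to M_\nu\xrightarrow{z_q}M_\nu\to(M'_\nu)^2\to0,
\]
and $z_q$ generates the ideal of entries of $\sigma_q-1$. The sequence remains exact on the parts of multiplicative type, which are $\cK$-projective.
\end{proposition}

\begin{proof}
By \cite{Car94}, Galois acts through $\GL_2(R_\nu)$. On the $q$-new part, $\sigma_q-1$ is nilpotent and kills the image of $F_q+w_q$. Since $F_q$ is not scalar modulo $\fm$, that image is a free direct summand of rank one. So $\sigma_q-1$ is a multiple of a primitive nilpotent matrix. The trace of that matrix against $\tau$ is a unit, which gives the claim about entries.

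The kernel of $z_q$ is the old part, which is saturated by Ihara's lemma. The component group at $q$ is Eisenstein \cite{Rib90}, so $(\sigma_q-1)M_\nu$ is the whole toric part. On the quotient of the new submodule by $z_qM_\nu$, the element $F_q$ therefore acts as $-w_q$. Every simple Galois quotient is isomorphic to $V$, on which $F_q$ is not scalar. So this quotient vanishes, and the sequence is exact.

Next we show that $M^0_\nu\to(M_\nu'^0)^2$ is onto. By the Artin--Schreier sequence and Serre duality, it suffices to show that two regular differentials on the special fibre at $2$, with equal pullbacks under the two degeneracy maps, vanish. If $o_1,o_2\ge1$ are the least orders of their $q$-expansions at the cusps, then $o_1\ge q_\nu o_2\ge q_\nu^2o_1$. So both differentials vanish.

Since all of $M_\nu$ is ordinary, $M_\nu/M_\nu^0$ is dual to $M_\nu^0$. Hence $(M'_\nu/M_\nu'^0)^2$ has saturated image in $M_\nu/M^0_\nu$, and the long exact sequence gives exactness at the remaining place. Projectivity follows from the free action on the open special fibre.
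\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selmer} for image $S_3$]
If $E$ is ordinary or multiplicative at $2$, we use only ordinary classes in $\cL_2$ and write $l_2$ for $l_2^\flat$. Let $W\subset\Sel_2(E)$ be the subgroup of classes lying in $\cL_v^\perp$ for every $v$. By Lemma~\ref{lem:detect} we can choose a set $Q$ of $s\ge\dim W-\epsilon$ primes whose functionals on $W$ are independent.

We apply Lemma~\ref{lem:det} to $\Hom_\cK(\Xi,M)$, with $\Lambda=\Z_2$. The kernel of a surjection of exact complexes is exact. So Proposition~\ref{prop:raise} gives, by induction, the same sequence for each module $\prod_{q'\in I}z_{q'}M_\nu$ with $q\notin I$. This yields the exact sequences in (D1), and it shows that the kernel of $\prod z_q$ is the sum of the old parts.

We have $M_0=H^{2^s}$, and we let $\iota$ map into the first summand. Let $\pi$ be $\prod(1-w_q)$ followed by the first projection and the old $\pi$. It kills the old parts, because $q_\nu+1-a_{q_\nu}\to0$. The composite $\pi\iota$ is the number $\eta$ given by \eqref{eq:gain}. Condition (D2) follows from \eqref{eq:PT}. Each $\theta_q$ has trace zero, and $\theta_q(\sigma_q)$ is a primitive nilpotent matrix with projection $e_{F_q}$.

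Let $\cT$ be the lattice of integral classes in the span of the $\theta_q$. Let $\cT^\flat$ be the sublattice of ordinary classes, with $\cT^\flat=\cT$ if that notion does not apply. Reciprocity with $W$ gives $\cT^\flat\subset\bigoplus2\Z_2\theta_q$.

Choose a basis $\vartheta_1,\dots,\vartheta_s$ of $\cT$ whose first $s-1$ members lie in $\cT^\flat$. A class is integral as soon as its traces are \cite{Car94}, so there are elements $x_j\in\fp$ of the trace algebra dual to this basis. Lemma~\ref{lem:det}(b) gives $\kappa=\eta\,\vartheta_s/[\bigoplus\Z_2\theta_q:\cT]$, up to a unit. By part (c), applied to the parts of multiplicative type, $\kappa\in\cT^\flat$. Hence $[\bigoplus\Z_2\theta_q:\cT^\flat]$ divides $\eta$, and $v_2(\eta)\ge s$.

Let $\gamma_\ell$ be the exponent of $2$ gained at $\ell$ through \eqref{eq:gain} and Lemma~\ref{lem:twist}. We have shown that
\[
v_2(m_E)-\dim\Sel_2(E)\ge\sum_\ell(\gamma_\ell-l_\ell)-(\gamma_P+l_\infty+\epsilon).
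\]
By \eqref{eq:cost}, the last bracket is at most $1+[\Delta\sim-1]+[\Delta\sim-2]$. By Lemma~\ref{lem:loss}, each term of the sum is nonnegative. Indeed, $\gamma_\ell\ge1$ at every bad prime, $\gamma_2=3$ if $n\ge3$, and $h_\ell\le1$ at an odd additive prime of $E_0$. At a twisting prime, $\gamma_\ell\ge h_\ell+1$.

Fix an odd prime at which $V$ is ramified. Its term is at least $1$. This is clear if it is a twisting prime, if it is multiplicative (so that $v_\ell(\Delta)$ is odd), or if inertia contains an element of order $3$ (so that $h_\ell=0$). For type III it follows from Lemma~\ref{lem:type}.

If $\Delta\sim-1$, then $h_\ell=0$ at this prime, and Lemma~\ref{lem:type} makes its term at least $2$. If $\Delta\sim-2$, then either $n=1$ with $v_2(\Delta)$ odd, or $n\ge3$ with $h_2\le1$. In both cases the term at $2$ is at least $1$. So the right side is nonnegative.
\end{proof}

\section{Deforming homology at Taylor--Wiles primes}\label{sec:TW}

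From now on the mod $2$ image is $C_3$. Let $X$ be $X_0(N_0P)$ if $8\nmid N$. If $8\mid N$, let $X$ be its quotient by the subgroup of order $4$ in $\langle t,w_2\rangle$ that fixes $f_0$. The parametrization factors through this quotient, as $E_0(\Q)[2]=0$. The quotient map is surjective on the $\fm$-part of homology, so Ihara's lemma persists.

Let $\cK$ be generated by the $w_\ell$ for odd $\ell\mid N_0$, together with $w_2$ if $n=1$. Unipotent elements have trivial image in $\cK$, so $\cK$ acts freely on the cusps. The number \eqref{eq:gain} is then $\eta_0$, where
\begin{equation}\label{eq:eta0}
v_2(\eta_0)=v_2(m_{E_0})-g(N_0)+[4\mid N].
\end{equation}

\subsection{The family}

Call $q$ \emph{Taylor--Wiles} if $q_\nu\equiv1\pmod{4^\nu}$ and $2$ is a $2^\nu$-th power modulo $q_\nu$. Call it \emph{split} if moreover all primes in $S$ are $2^\nu$-th powers. Let $D_\nu$ be the quotient of $\F_{q_\nu}^\times$ of order $2^\nu$. The level at $q$ will be the subgroup of the Iwahori subgroup on which both diagonal entries are trivial in $D_\nu$.

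This defines an \'etale cover of the compact curve of level $\Gamma_0(q)$. So the patched module $M$ is flat over $\Z_2[[y_1,y_2]]$, where $\delta_i=1+y_i$ are the two diamond operators.

The Hecke operator $\sw$ of the Weyl element satisfies $\sw^2=q_\nu+\frac{q_\nu-1}{2^\nu}(\cdots)$, so $\sw^2=1$ on $M$. There are commuting operators $U_1=U_q$ and $U_2$, and conjugation by $\sw$ exchanges the indices of the $U_i$ and of the $\delta_i$. Normalize $F_q$, $\sigma_q$ and these operators by local--global compatibility \cite{Car86}, so that $F_q$ has eigenvalues $U_i$ and $\sigma_q$ has eigenvalues $\delta_i$. Put $u=U_1-U_2$ and $\se=1+\sw$. On $M$ we have
\begin{equation}\label{eq:ES}
u(\sigma_q-\delta_2)=(\delta_1-\delta_2)(F_q-U_2).
\end{equation}
Indeed, at level $\nu$ this holds on principal series. In general the two sides differ by $\frac{1-q_\nu}{2^\nu}U_1\delta_1(\sigma_q^{2^\nu}-1)$, which tends to $0$.

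We shall impose one of two substitutions, with a new variable $a=a_q$.
\begin{enumerate}[label=(\Roman*)]
\item $\delta_i=1+a(U_i-t_q)$, if $q$ is split and $t_q=\frac12\tr\rho(F_q)\in\Z_2$.
\item $\delta_1=\delta_2^{-1}=(1+aU_1)/(1+aU_2)$, for any Taylor--Wiles prime $q$.
\end{enumerate}

\begin{proposition}[The family]\label{prop:family}
Let $Q$ be a set of such primes, each with a chosen substitution. There is a finite free $\Z_2[[a_q:q\in Q]]$-module $\cM$, an equivariant quotient of $M[[a_q:q\in Q]]$, with $\cM/(a_q:q\in Q)=H$. Setting one variable to zero removes that prime. The module $\cM$ is free over $\cK$, and on it
\[
\sigma_q=1+a_q(F_q-t_q)\ \text{ in case \textup{(I)}},\qquad
\sigma_q\equiv1+a_q(2F_q-\tr F_q)\pmod{a_q^2}\ \text{ in case \textup{(II)}}.
\]
\end{proposition}

\begin{proof}
We treat one prime at a time, simultaneously for all levels at the remaining primes. The base ring $\Lambda$ includes the earlier variables $a$ and the later variables $y$. Flat complete modules are topologically free, and Ihara's lemma persists from step to step by Nakayama's lemma.

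The quotient $\bar M=M/(y_1-y_2)$ has the level given by the Iwahori subgroup with determinant trivial in $D_\nu$. Let $\bar H$ be the module for the corresponding subgroup of $\GL_2(\Z_q)$, with pullback $i\colon\bar H\to\bar M$ and pushforward $j$. Then $ij=\se$, and
\begin{equation}\label{eq:us}
u\sw=U_1\se-\se U_1=(U_1i,-i)\circ(j,jU_1).
\end{equation}
By Ihara's lemma this is a surjection followed by a split injection. So $u\bar M=i\bar H\oplus U_1i\bar H$, and $\bar M/u\bar M$ is flat over $\Lambda[[y_1]]$ and killed by $\se$.

Let $M_a$ be the quotient of $M[[a]]$ by the substitution. It is flat over $\Lambda[[a]]$, and $\sw$ acts on it. On $M_a$ the operator $y_1-y_2$ is a multiple of $u$. So $M_a/uM_a$ is the quotient of $(\bar M/u\bar M)[[a]]$ by one relation of the form $y_1-a(\cdots)$. It is therefore flat and killed by $\se$. Thus $uM_a$ is a direct summand containing $\se M_a$, with fibre $iH\oplus U_1iH$ at $a=0$.

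Lift a topological basis of $iH$ to $\se M_a$, and let $\cM$ be the closed span of the lifts. Then $uM_a=\cM\oplus U_1\cM$. On $uM_a/\cM$ we have $\sw\equiv-1\pmod a$, so $\sw-1$ is injective there. Hence $\cM$ is the module of $\sw$-invariants in $uM_a$. That is, $\cM=\se M_a$, and it is stable under all operators commuting with $\sw$.

The formulas for $\sigma_q$ follow from \eqref{eq:ES}. The central elements $w_\ell^2$ act through powers of the $\delta_1\delta_2$. They act trivially, because $q$ is split in case (I) and $\delta_1\delta_2=1$ in case (II). So $\cK$ acts on $\cM$, and freeness follows from that of $H$.
\end{proof}

\subsection{Trivial primes}

Let $Q_0$ be an ordered set of split primes with $\rho(F_q)=1$, such that each is a $2^\nu$-th power modulo the later ones. We use substitution (I) at all of them. By \eqref{eq:PT}, there is an endomorphism $\Theta$ of $(B\otimes\Q)^{Q_0}$ that sends $(\theta(\sigma_q))_q$ to $(\theta(F_q))_q$ for all trace-zero classes $\theta\in\cV_{Q_0}$. Let $\mathbf a$ act by $a_q$ on the factor indexed by $q$.

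\begin{proposition}[Variation of the degree]\label{prop:trivial}
For $Q=Q_0$, the maps $\iota$ and $\pi$ extend to equivariant maps between $T_\Lambda$ and $\cM$, where $\Lambda=\Z_2[[a_q]]$. Their composite is multiplied by $\det(1-\mathbf a\Theta)$.
\end{proposition}

\begin{proof}
By Schur complements, it suffices to add one prime $q$. So let $H$, $\iota$, $\pi$ and $\eta=\pi\iota$ already be defined over $\Lambda$. Let $\Theta$ be the $3\times3$ matrix sending $\theta(\sigma_q)$ to $\theta(F_q)$ on the trace-zero classes that satisfy the conditions at the earlier primes.

\emph{Step 1: removing one variable.} The operators $U_i$ and $\delta_1/\delta_2$, and those used at earlier primes, preserve the components of the curve that are permuted by $\delta_2$. Hence $M=M^\circ[[y_2]]$ with $M^\circ=M/y_2$, and the Galois action is twisted by a character with values in $\delta_2^{\Z_2}$. With $y=\delta_1/\delta_2-1$ and $v=(1+a(U_2-1))^{-1}$, we get
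\[
M_a=M^\circ[[a]]/(y-avu).
\]
The twisting character is trivial wherever $U_2=1$. Put $M_0=M^\circ/y$.

On $uM_0=iH\oplus U_1iH$, the map $\pi$ induces a map to $T_\Lambda[U_1]/(U_1-1)^2$, where $u$ acts as $2(U_1-1)$. Define
\[
\pi^*=\pi j(U_1-1)\colon M_0\to T_\Lambda,\qquad\iota^*=(U_1-1)i\iota\colon T_\Lambda\to M_0 .
\]
Both are killed by $\fp$ and by the $U_i-1$. We adjoin $U_1,U_2,v$ to $R$, and ``locally'' will mean after localizing at the annihilator of $\pi^*$. By \eqref{eq:us}, $\pi^*(z)$ is the image of $uz$ under $\pi$ followed by $U_1\mapsto1$. Consequently
\begin{equation}\label{eq:usquare}
\pi^*(z)=0\quad\text{whenever }u^2z=0\text{ locally in }M_0 .
\end{equation}

\emph{Step 2: a cubic relation.} Let $\Sigma^0$ and $F^0$ be the trace-zero parts of $\rho_R(\sigma_q)$ and $\rho_R(F_q)$ on $M^\circ$. By \eqref{eq:ES}, $u\Sigma^0=yF^0$. By Lemma~\ref{lem:tangent} and \eqref{eq:PT}, the ideal of traces is generated locally by $y$ and the entries of $\Sigma^0$. Also $y^2=-4\det\Sigma^0$. So the square of this ideal is contained in its product with the ideal of entries of $\Sigma^0$.

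It follows that $F^0=\tilde\Theta\Sigma^0$ locally, for a $3\times3$ matrix $\tilde\Theta$ lifting $\Theta$. Thus $\det(u-y\tilde\Theta)$ kills the entries of $\Sigma^0$, and hence it kills $y^2$. As $y$ is a nonzerodivisor, we have locally on $M^\circ$
\begin{equation}\label{eq:cubic}
0=\det(u-y\tilde\Theta)=u^3-c_1u^2y-c_2uy^2-c_3y^3 .
\end{equation}

\emph{Step 3: extending $\pi$.} The map $\pi^*$ extends linearly to $M_a$. We claim that it kills the kernel of $u$ on $M_a$.

Suppose first that $uz=yz_1$ in $M^\circ$. Then $\pi^*(z)=0$. Applying \eqref{eq:cubic} to $z$ and cancelling $y$ gives $u^2z_1\in yM^\circ$ locally, so $\pi^*(z_1)=0$ by \eqref{eq:usquare}. The same applies to power series in $a$. Now if $uz=(y-avu)z_1$, then $u(z+avz_1)=yz_1$, and so $\pi^*(z)=0$.

Hence $uz\mapsto\pi^*(z)$ is a well-defined map on $uM_a$. Its restriction to $\cM$ extends $\pi$.

\emph{Step 4: extending $\iota$.} Given an element of $M_0$ killed by $u$, lift it to $z\in M^\circ$, write $uz=yz_1$, and send it to $z-avz_1\in M_a$. This does not depend on the lift, and it commutes with all operators. So it carries $\iota^*$ to a map $\iota_a^*$ that is killed by $\fp$ and by the $U_i-1$.

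For $t\in T$, choose $m\in M^\circ$ with $um=i\iota(t)$ in $M_0$. Then $\pi^*(m)=\eta t$, and $z=u^2m$ lifts $2\iota^*(t)$. By \eqref{eq:cubic}, locally $z_1=(c_1u^2+c_2uy+c_3y^2)m$. Substituting $y=avu$, we find locally
\begin{equation}\label{eq:iota}
2\iota_a^*(t)=u^2\det(1-av\tilde\Theta)\,m .
\end{equation}
Since $M_a/uM_a$ is torsion-free over $\Lambda[[a]]$, it follows that $\iota_a^*(t)\in uM_a=\cM\oplus U_1\cM$. Being killed by $\fp$ and $U_1-1$, it equals $(U_1-1)\iota(t)$ for a unique equivariant map $\iota$ into $\cM$. This map extends the old one.

Finally, map \eqref{eq:iota} to $T_\Lambda[[a]][U_1]/(U_1-1)^2$. The left side becomes $2(U_1-1)\pi\iota(t)$. The right side becomes $2(U_1-1)\det(1-a\Theta)\pi^*(m)$. So the new composite is $\eta\det(1-a\Theta)$.
\end{proof}

\subsection{Monodromy}

Let $E_0$ be multiplicative at $\ell$, possibly $\ell=2$, and let $2^\mu$ be the $2$-part of $v_\ell(\Delta)$. Then $\mu\ge1$, as $\Delta$ is a square. Grothendieck's monodromy operator $\sN$ at $\ell$ commutes with the Hecke correspondences. So it acts on $\cM$, compatibly with $\iota$ and $\pi$. We have $\sN T=2^\mu T'$, where $T'$ is the toric line.

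\begin{lemma}[Toric part]\label{lem:toric}
The image $\sN\cM$ is a direct summand of $\cM$ over the base ring, and it is free over $\cK$.
\end{lemma}

\begin{proof}
The supersingular points of $X$ in characteristic $\ell$ have no extra automorphisms, and $\cK$ permutes them freely. So after localizing at $\fm$ the monodromy pairing is perfect. Hence $\sN H$ is saturated and free over $\cK$, and its rank is half that of the $\ell$-new part of $H$.

On $\cM$ we have $\sN^2=0$ and $(U_\ell^2-1)\sN=0$. On the old part of $H\otimes\Q$, the operator $U_\ell^2-1$ is invertible. So the generic rank of $\sN$ on $\cM$ is at most its rank modulo the maximal ideal. The lemma follows.
\end{proof}

\section{Proof for image $C_3$}\label{sec:C3}

Let $W\subset\Sel_2(E)$ consist of the classes that are trivial at every additive prime of $E$ and lie in $\cL_\ell^\perp$ at every other prime. The line $\cC_\infty$ is spanned by $t^+$ or $t^-$, and so it pairs nontrivially with $\eps(c)$. By reciprocity with $\eps$, the classes in $W$ are trivial at $\infty$. In particular, no nonzero class in $W$ is inflated from $G$.

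The odd additive primes of $E$ are the twisting primes and the odd primes at which $V$ ramifies. Let $a_E\ge1$ be their number. At $2$, the definition of $W$ costs at most $1$, $2$, $1$ or $3$ dimensions, for $n=0$, $1$, $2$ or $n\ge3$ respectively. So Lemmas~\ref{lem:twist} and~\ref{lem:loss} and \eqref{eq:eta0} give
\begin{equation}\label{eq:count}
v_2(m_E)-\dim\Sel_2(E)\ge v_2(\eta_0)-\dim W+a_E-1 .
\end{equation}
We first show that $v_2(\eta_0)\ge\dim W-1$, and then exclude the case of equality.

\subsection{The choice of primes}

Enlarge $S$ by primes $p$ with $a_p$ odd whose Frobenius elements separate the quadratic characters unramified outside $2N$.

For each odd multiplicative prime $\ell$ of $E_0$, choose a Taylor--Wiles prime whose Frobenius has order $3$ modulo $2$, and modulo which $\ell$ is the only nonresidue in $S$. Let $Q_1$ be the set of these primes, with substitution (II). Using new variables $b=(b_{qp})$, put
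\[
x_q=a_q-\sum_pb_{qp}\bigl(T_p-\lambda(T_p)\bigr)\qquad(q\in Q_1).
\]

Restricting the classes in $H^1(Q_1,B/2)$ and $H^1(Q_1,B^\vee(1)\otimes\Q_2/\Z_2)$ to $\ker\rho\subset\bG$ defines an abelian quotient of $\ker\rho$. It is a finitely generated $\Z_2[\tau]$-module. Let $\mathcal G$ be the image of $\tau-1$ on it, so that $\mathcal G/2$ is an $\F_4$-vector space. For each element of $\mathcal G/2$, choose a prime whose Frobenius is a commutator $[\tau,g]$, $g\in\ker\rho$, representing that element. Such commutators are trivial on all Galois $2$-extensions of $\Q$. So we may assume that these primes form a set $Q_0$ as in Proposition~\ref{prop:trivial}. Put $\mathbf W=\Hom_{\F_4}(\mathcal G/2,V)\subset V^{Q_0}$.

Let $\cO=\Z_2[b]_{(2)}$, with residue field $\Bbbk$, and let $\cO'=\Z_2[a_q\,(q\in Q_0),b]_{(2)}$. We write $v_2$ for the valuations of these rings. Let $\cT$ be the $\cO$-lattice of integral trace-zero classes, ramified at $Q_0\cup Q_1$, on which the $dx_q$ vanish. Evaluation at the $\sigma_q$ and at the $F_q$, for $q\in Q_0$, gives maps
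\[
\Sigma,F\colon\cT\to B^{Q_0}\otimes\cO,\qquad\text{and we put}\quad\Phi=\Sigma-\mathbf aF .
\]
Let $d_1=v_2(\det\Sigma)$ and $d_2=v_2(\det\Phi)$.

Apply $\Hom_\cK(\Xi,\cdot)$ to the family for $Q_0\cup Q_1$. We use Lemma~\ref{lem:det} with $\Lambda=\Z_2[[a_q\,(q\in Q_0),b]]$ and $z_q=a_q$ for $q\in Q_1$. Condition (D2) follows from Proposition~\ref{prop:family} and \eqref{eq:PT}. By Proposition~\ref{prop:trivial} and block expansion, the element in Lemma~\ref{lem:det}(a) is
\[
\eta=\eta_0\,D(b)\,\det\Phi/\det\Sigma ,
\]
where $D(b)$ is a polynomial with constant term $1$. Hence
\begin{equation}\label{eq:val}
v_2(\eta)\ge0,\qquad v_2(\eta_0)\ge v_2(\eta)+d_1-d_2 .
\end{equation}

\subsection{The cokernel of $\Phi$}

Let $\bar\Sigma$ and $\bar\Phi$ be the reductions modulo $2$, and put $d=\dim\ker\bar\Sigma\le d_1$. Let $X^*$ be the annihilator of the image of $\bar\Sigma$; it has dimension $d$.

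The lattice $\cT$ contains all integral classes that are locally trivial at $S\cup Q_1$. By Poitou--Tate duality, $X^*$ is therefore spanned inside the space of values $(\xi(F_q))_q$ of classes $\xi\in H^1(Q_1,B^\vee(1)\otimes\Q_2/\Z_2)$ that take $2$-torsion values on $\mathcal G$. So $X^*\subset\mathbf W\otimes\Bbbk$. By reciprocity, $W$ embeds in $X^*$, and so $d\ge\dim W$.

The map $F$ sends $\ker\bar\Sigma$ onto a subspace $X_1\subset\mathbf W\otimes\Bbbk$. Its kernel $\cI$ consists of the classes whose projection to $V$ is inflated from $G$.

\begin{lemma}\label{lem:invisible}
We have $\dim\cI\le[\chi_2\in\cZ_2]+[\omega\eps\in\cL_v\text{ for all }v]\le1$.
\end{lemma}

\begin{proof}
The space $\cT/2$ embeds in $H^1(Q_0\cup Q_1,B/2)\otimes\Bbbk$ modulo $\eps$. The projection of $\cI$ to $V$ accounts for the second bracket. Its kernel consists of quadratic characters satisfying the conditions $\cZ_v$.

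By Lemma~\ref{lem:scalar}(a), these characters lie in the span of $2$, the odd multiplicative primes $\ell$ of $E_0$, and $Q_1$. This span has dimension $2\#Q_1+1$, and it maps onto $\prod_\ell\Q_\ell^\times/\Q_\ell^{\times2}$. The kernel of that map is generated by an element equivalent to $2$ in $\Q_2$. So the characters form a space of dimension at most $\#Q_1+[\chi_2\in\cZ_2]$.

On such a character, $da_q$ measures the ramification at $q$, and $dT_p$ is the value at $p$. These functionals separate the characters. So the generic conditions $dx_q=0$ cut the dimension down to at most $[\chi_2\in\cZ_2]$. The last inequality is Lemma~\ref{lem:scalar}(c).
\end{proof}

The pairing $Z=\sum_qa_q\langle x_q,x_q^*\rangle$ on $\mathbf W\otimes\Bbbk$ is the trace of a generic Hermitian form over $\Bbbk(\omega)$, because $Q_0$ exhausts $\mathcal G/2$.

\begin{lemma}[Generic Hermitian forms]\label{lem:herm}
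Let $\Bbbk$ be a field of characteristic $2$ not containing $\omega$. Let $X_1,X^*$ be $\Bbbk$-subspaces of a finite-dimensional $\Bbbk(\omega)$-space, with $\dim X_1\le\dim X^*$, and let $Z$ be the trace of a generic Hermitian form. Then the left kernel of $Z$ on $X_1\times X^*$ is zero, unless $X_1=X^*$ has odd dimension. In that case the kernel is a line, and no nondegenerate bilinear form on $X_1$ vanishes on it.
\end{lemma}

\begin{proof}
Let $x$ and $x^*$ be nonzero vectors in the left and right kernels. Differentiating in the parameters shows that $h(x,x^*)$ has trace zero for every Hermitian form $h$. This forces $x$ and $x^*$ to be proportional over the field of parameters. So the left kernel vanishes if $\dim X_1<\dim X^*$.

If the dimensions are equal and the kernels are nonzero, they are the same line. This line lies in $X_1\cap X^*$ and is orthogonal to $X_1+X^*$. By the previous case $X_1=X^*$. As $Z$ is alternating, the dimension is odd.

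A nondegenerate form $\beta$ in odd dimension is not alternating, and $X_1\ne\omega X_1$. So, after a transcendental extension, there is $x\in X_1$ with $\beta(x,x)\ne0$ and $\omega x\notin X_1$. Specialize $Z$ to the generic form having $x$ in its radical. By what we have proved, this is nondegenerate on the even-dimensional space $X_1/x$. So the generic kernel specializes to $x$, and $\beta$ does not vanish on it.
\end{proof}

Dividing $\Sigma$ by $2$ gives a pairing $\beta$ on $\ker\bar\Sigma\times X^*$. It is perfect exactly when $d_1=d$.

\begin{proposition}\label{prop:corank}
The cokernel of $\Phi$ is cyclic. If $d_2>0$, then one of the following holds:
\begin{enumerate}
\item $\ker\bar\Phi$ is spanned by $\cI\ne0$;
\item $d$ is odd, and $d_2=1$ if $d_1=d$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Schur complement, the corank of $\bar\Phi$ is at most that of $Z$ on $\ker\bar\Sigma\times X^*$. If $\cI\ne0$, then $\dim X_1=d-1$, so this corank is $1$ by Lemma~\ref{lem:herm}. Also $\cI\subset\ker\bar\Phi$, which gives (a).

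If $\cI=0$ and $d_2>0$, then $X_1=X^*$, the number $d$ is odd, and the corank is $1$. Suppose that $d_1=d$. Then $2^{-d}\det(\Sigma-2\mathbf aF)$ reduces to a nonzero multiple of $\det(\beta-Z)$. The part of degree $d-1$ of the latter is, up to a nonzero factor, the value of $\beta$ on the kernel of $Z$. This is nonzero by Lemma~\ref{lem:herm}. So the part of degree $d-1$ of $\det\Phi$ has valuation $1$.
\end{proof}

\begin{proposition}\label{prop:border}
We have $v_2(\eta)\ge d_2-1$, and hence $v_2(\eta_0)\ge\dim W-1$. If $v_2(\eta)=d_2-1$, then $\ker\bar\Phi$ is spanned by the reduction of a primitive class
\[
\kappa'-\kappa''-2\eta\theta_0\in\cT\otimes\cO'.
\]
Here $\theta_0$ is integral, and $\kappa',\kappa''$ are classes given by Lemma~\ref{lem:det}\textup{(b)} after adding one more split prime.
\end{proposition}

\begin{proof}
Choose a commutator $\gamma=[\tau,g]$ with $\rho(\gamma)=t_0+2Y$, where $t_0\in\Z_2$, $Y\in B$ and $\pr Y\ne0$. As $k=1$, every nonzero value of $\pr Y$ is possible. Given $q\in Q_0$, choose split primes $q'$ and $q''$ with Frobenius $\gamma$ and $\gamma F_q$, and use substitution (I) at them.

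Adding $q'$ to the family, Lemma~\ref{lem:det}(b) gives an integral class $\kappa'$ with $\kappa'(\sigma_{q'})=2\eta Y$, up to a sign that we absorb. It is killed by the $dx_{q_1}$ for $q_1\in Q_1$, and by $\Sigma-\mathbf aF$. We define $\kappa''$ from $q''$ in the same way.

For any dual class $\xi$ unramified at $q'$ and $q''$, we have $\langle Y,\xi(\gamma F_q)-\xi(\gamma)\rangle=\langle Y,\xi(F_q)\rangle$. So Poitou--Tate duality gives an integral class $\theta_0$ with the following properties. Its values at $\sigma_{q'}$, $\sigma_{q''}$, $\sigma_q$ are $Y$, $-Y$, $Y$. Its value at $F_q$ is $0$. It is locally trivial at all other places of $S\cup Q_0\cup Q_1$.

Then $\kappa'-\kappa''-2\eta\theta_0$ lies in $\cT\otimes\cO'$, and $\Phi$ maps it to $-2\eta Y_q$, where $Y_q$ is $Y$ placed at $q$. The elements $Y_q$ generate the cokernel of $\Phi$. Indeed, $X^*\subset V^{Q_0}\otimes\Bbbk$, so they span the cokernel of $\bar\Phi$ already at $\mathbf a=0$. Thus $2\eta$ kills this cyclic module of length $d_2$. The assertions follow, using \eqref{eq:val}.
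\end{proof}

\subsection{The last factor of $2$}

Suppose that Theorem~\ref{thm:selmer} fails for $E$. Then \eqref{eq:count}, \eqref{eq:val} and Proposition~\ref{prop:border} force
\[
a_E=1,\qquad d_1=d=\dim W,\qquad v_2(\eta)=d_2-1\ge0,
\]
with equality in \eqref{eq:count}. So $E=E_0$, $X^*=W\otimes\Bbbk$, and $\beta$ is perfect. Let $\kappa$ be the primitive class of Proposition~\ref{prop:border}. We derive a contradiction in each of three cases.

\medskip
\emph{Case 1: $E$ has a multiplicative prime $\ell$.} Apply Lemma~\ref{lem:det}(c) to $\sN\cM$, using Lemma~\ref{lem:toric}. It shows that $2^\mu$ divides $\eta$. Taking a trace as one further element $x_j$, it also shows that $2^\mu$ divides $\tr(\kappa(g)\rho(g))$ for every $g$. In particular $d_2\ge2$, so $\ker\bar\Phi$ is spanned by $\cI$, by Proposition~\ref{prop:corank}.

If $\mu=1$, then $\kappa$ is scalar modulo $2$ and torsion, by Lemma~\ref{lem:scalar}(d). A nonzero scalar class has an odd trace at some element of order $3$ modulo $2$. This is a contradiction.

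If $\mu\ge2$, we claim that $\kappa/2$ is integral, which contradicts primitivity. It suffices to show that a class with all traces in $2\cO'$ is integral. Adjoin a cube root of unity, diagonalize $\tau$, and make the cocycle vanish on $\tau$. Write $\mathsf b,\mathsf c$ for the off-diagonal entries of the corresponding deformation of $\rho$. The derivatives of the diagonal entries, and of all products $\mathsf b(g)\mathsf c(g')$, are even. At $\rho$ itself all $\mathsf b(g)$ and $\mathsf c(g)$ are even, and since $k=1$ there is a $g_0$ at which both have valuation $1$. Conjugate so that $\mathsf b(g_0)$ is constant. Then the derivatives of all $\mathsf c(g)$ are integral, and hence so are those of all $\mathsf b(g)$.

\medskip
\emph{Case 2: $E$ has no multiplicative prime, and $4\mid N$.} Now $W$ is the group of all classes that are unramified outside $S$ and locally trivial on $S$. It is an $\F_4$-vector space, so $d$ is even and $\cI\ne0$. We show that $\beta(\cI,W)=0$, contrary to perfectness.

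The image $B^\tau$ of the $\tau$-invariants in $B/4$ is Galois stable. Let $V_4$ be the quotient. An element $1+2Y$ of $G$ acts on $V_4$ by its determinant. So $V_4$ is a direct summand of the module induced from $\mu_4$ over the cubic field $\Q(E[2])$.

Let $\theta\in\cT$ reduce to an element of $\cI$. Its projection to $V$ is a combination of $\eps$ and $\omega\eps$. These are represented by $S$-units of the cubic field, so they lift to $H^1(G_S,V_4)$. Subtracting such a lift from the image of $\theta$, we obtain a class coming from $V=2V_4$. This class is unramified outside $S\cup Q_0$, and its value at $\sigma_q$ is $\pr(\theta(\sigma_q)/2)$. Reciprocity with $W$ now gives $\beta(\theta,W)=0$.

\medskip
\emph{Case 3: $N$ is a power of one odd prime $\ell$.} Here $Q_1$ is empty and $N$ is a square. The reduction at $2$ is ordinary, with $h_2=2$. By Lemma~\ref{lem:loss}(c) and equality in \eqref{eq:count}, $W$ is the group of everywhere unramified classes, and it has codimension $1$ in $\Sel_2(E)$.

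Again $d$ is even and $\cI\ne0$. By Lemma~\ref{lem:scalar}(b) and Lemma~\ref{lem:invisible}, the projection of $\kappa$ modulo $2$ is a nonzero multiple of $\omega\eps$, modulo $\eps$. So it does not vanish at $c$. We show on the contrary that $\kappa'(c)\equiv\kappa''(c)\equiv0\pmod2$.

Since $\dim\Sel_2(E)$ is odd, the root number is $-1$ \cite{Mon}, and $w_\ell$ fixes $f$. So our modules are built from the curve $Y=X/w_\ell$ and its Taylor--Wiles covers $\tilde Y$, all at split primes. We claim that every class in the $\fm$-part of $H_1(Y)$ on which $c=\pm1$ lifts to such a class on $\tilde Y$.

Granting this, the eigenspaces of $c$ on the family are direct summands, compatible with specialization. The class $\kappa'$ comes from the single extension given by reduction modulo $a_{q'}^2$, and each $\iota(t^\pm)$ lifts to an eigenvector in that extension. Hence $\kappa'(c)t^\pm\in(c\mp1)T_\Lambda\subset2T_\Lambda$, and likewise for $\kappa''$. This is the desired contradiction.

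It remains to prove the claim. Modulo $(1\pm c)H_1(Y)$, which lifts, the invariant classes are spanned by the real circles of $Y$. The anti-invariant ones are spanned by the cycles $p-cp$, for paths $p$ joining real points.

A point of the identity component of $\tilde Y$ is a point of the extended upper half-plane together with a nonzero vector modulo each $q_\nu$, taken up to $2^\nu$-th powers. These powers include $-1$ and the primes in $S$. The reflections defining the real points of $Y$ have rational eigenlines, with eigenvalues $\pm\ell^j$. So every real point lifts to a real point, and the cycles $p-cp$ lift.

A real circle is a chain of arcs joining cusps, which are represented by primitive vectors $v_0,\dots,v_L$. Each arc is fixed by a reflection with eigenvectors $v_{i-1}$ and $v_i$, and $\det(v_{i-1},v_i)$ is an $S$-unit. The product of two consecutive reflections generates the stabilizer of a cusp of odd width. So exactly one of them is trivial modulo $2$, and $L$ is even.

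Lift each arc using whichever of $v_{i-1},v_i$ has even index. The lifts are real, and they match at the cusps of even index. At a cusp $v_i$ of odd index they match as well, because its unipotent stabilizer carries $v_{i-1}$ to an $S$-unit multiple of $v_{i+1}$ modulo each $q_\nu$. So the circle lifts to a real circle, and the claim follows.

\medskip
This completes the proof of Theorem~\ref{thm:selmer}. As $r(E)\le\dim\Sel_2(E)$, Theorem~\ref{thm:main} follows from it and from Section~\ref{sec:torsion}. \qed

\section{Prime conductor and examples}\label{sec:examples}

Let $E$ be optimal of prime conductor $p$. Let $\sum_ic_ie_i$ be its primitive eigenvector in the supersingular module, and let $w_i$ be half the number of automorphisms of the $i$th supersingular curve. Mestre's formula \cite{Mes} reads $\sum_iw_ic_i^2=m_E\cdot\#E(\Q)_{\rm tors}$. So Theorem~\ref{thm:main} extends the divisibility by $4$ in \cite{KS} to all ranks and both root numbers.

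\begin{corollary}
If $E$ has prime conductor, then $2^{r(E)}$ divides $\sum_iw_ic_i^2$.
\end{corollary}

The theorem is sharp in each of the three cases of the proof, as the following curves from Cremona's tables \cite{Cre} show.
\[
\begin{array}{clcc}
\text{curve}&\text{mod $2$ image}&\text{rank}&m_E\\ \hline
65a&C_2&1&2\\
433a&S_3&2&28\\
196a&C_3&1&6
\end{array}
\]
For $433a$ there is no local loss, and two level-raising primes detect the whole Selmer group. The curve $196a$ has equation $y^2=x^3-x^2-2x+1$. For it $W=0$, and the factor $2$ comes from $w_7$. It has the type of conductor considered in Case~2 of Section~\ref{sec:C3}, where \eqref{eq:count} leaves no room to spare.

\end{document}
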